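\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{lemmaA}{Algebraic Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{K\"ahler and Einstein Submanifolds\\ and the Janet Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $n(2n+1)$ is the least dimension of a Euclidean space in which every real analytic K\"ahler manifold of complex dimension $n\geq2$ can be locally isometrically embedded. The Janet--Cartan dimension is also optimal for K\"ahler--Einstein, Einstein and conformally flat metrics. Moreover, the generic vacuum spacetime has embedding class six, whatever the signature of the flat ambient space.
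\end{abstract}

\section{Introduction}

Let $M^m$ be a Riemannian manifold and set $s=m(m+1)/2$. If the metric is real analytic, Janet \cite{Ja} and Cartan \cite{Ca} proved that $M^m$ embeds locally and isometrically in $\R^s$. Friedman \cite{Fr} extended this to indefinite metrics and pseudo-Euclidean spaces. The dimension $s$ cannot be lowered in general, because a metric consists of $s$ arbitrary functions of $m$ variables (see \cite{GR}). This count does not apply to special metrics. A K\"ahler or conformally flat metric is given by a single function, and an Einstein metric by functions of $m-1$ variables. This raises the problem of finding the least dimension that suffices for each of these classes.

The known obstructions come mostly from the Gauss and Codazzi equations in low codimension. A K\"ahler manifold $M^{2n}$ of positive Ricci curvature needs codimension at least $n$ by \cite{FHZ}, and no open subset of $\C P^n$ embeds in $\R^{4n-3}$ by \cite{AK}. Applying the count above to a totally real submanifold shows that some K\"ahler metrics need dimension $n(n+1)/2$, which is about a quarter of $s=n(2n+1)$. Conformally flat metrics in low codimension were studied in \cite{Mo}, and other special metrics in \cite{BBG} and \cite{IL}. For Einstein metrics the question goes back to Kasner \cite{Ka}, who showed that a nonflat vacuum spacetime is never a hypersurface of a flat space. The least codimension of a spacetime in a flat space of any signature is its \emph{embedding class}, which is at most six for analytic metrics. Bounds for particular solutions are found in \cite[Chapter 37]{St} and \cite{DT}. To our knowledge, no K\"ahler or Einstein metric with $m\geq4$ was known to need dimension $s$.

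We solve the problem for the following classes of metrics on open subsets of $\R^m$, where $\lambda\in\R$ and $\epsilon=\pm1$ are fixed.
\begin{enumerate}[(a)]
\item K\"ahler metrics on $\R^m=\C^n$, $n\geq2$.
\item K\"ahler metrics on $\R^m=\C^n$, $n\geq2$, with $\Ric=\lambda g$.
\item Metrics with $\Ric=\lambda g$, $m\geq4$, in Gaussian coordinates, that is, $g_{im}=\epsilon\delta_{im}$ and $(g_{ij})_{i,j<m}$ is positive definite.
\item Metrics conformal to the Euclidean one, $m\geq3$.
\end{enumerate}
Every Riemannian or Lorentzian Einstein metric is locally of the form (c). All immersions are of class $C^\infty$. We say that the \emph{generic metric of a class does not immerse} in a given space if there is a real polynomial $\Phi$, in the $g_{ij}$ and finitely many of their derivatives, with two properties: $\Phi(g)\equiv0$ for every member $g$ that admits an isometric immersion into that space, and $\Phi(g)\not\equiv0$ for some real analytic member. The jets with $\Phi\neq0$ are then open and dense among the jets of the class, by Lemma \ref{jets} below. Near a point where $\Phi(g)\ne0$, no open subset can be immersed.

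\begin{theoremA}
The generic metric of each of the classes (a), (b), (c) with $\epsilon=1$, and (d) does not immerse in $\R^{s-1}$. Therefore $s$ is the least dimension of a Euclidean space in which all real analytic metrics of the class embed locally and isometrically.
\end{theoremA}

\begin{remark}
The theorem includes Ricci-flat K\"ahler metrics. For instance, the generic hyperk\"ahler metric in dimension four needs $\R^{10}$.
\end{remark}

Our second result allows the ambient metric to be indefinite. Theorem A does not extend to this setting in general, since the metrics in (d) embed in the light cone of $\R^{m+1,1}$. It does extend in the case that arises in relativity.

\begin{theoremB}
The generic Einstein metric in dimension four, Riemannian or Lorentzian and with any given constant $\lambda$, does not immerse in any pseudo-Euclidean space of dimension nine. In particular, there are real analytic vacuum spacetimes all of whose open subsets have embedding class six.
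\end{theoremB}

Our argument has a loose parallel in the work of de Carvalho and Guimar\~aes \cite{CG} on real K\"ahler submanifolds, which builds on \cite{DF}. They compare an immersion with its conjugate, and use complexification as an algebraic substitute when no conjugate immersion exists. The comparison yields a null subspace made of normal vectors, which they analyze using the bound on the codimension. Here the substitute for a second immersion is a derivation of the field of jets of the first. Such derivations behave like variations of high frequency. As in Nash's construction \cite{Na}, their amplitudes enter quadratically in the second variation of the metric. We show that, below dimension $s$, this forces the amplitudes to span a null subspace of the complexified normal space. That is impossible in Euclidean space, and in the setting of Theorem B it leaves a single configuration to exclude. We also use standard differential algebra \cite{Ko} and characteristic varieties, which were applied to isometric embeddings in \cite{BBG}.

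Section \ref{SecPre} describes the jets of each class and constructs the variations. In Section \ref{SecEuc} we find the null subspace and deduce Theorem A. Section \ref{SecInd} contains an algebraic lemma and the proof of Theorem B.

\section{Preliminaries}\label{SecPre}

This section has three parts. We first collect the properties of the four classes that we need. We then show that if no polynomial $\Phi$ exists, there is an immersion with generic metric over a suitable field. Finally, we attach amplitudes to null covectors.

We write $O(k)$ for a power series with no terms of degree less than $k$, and $\xi\odot\zeta=\frac12(\xi\otimes\zeta+\zeta\otimes\xi)$. Inner products are always extended bilinearly to larger fields.

\subsection{Jets of special metrics}

Each class is defined by a sign condition on $g$ and by equations $E(g)=0$ of orders $e\in\{0,1,2\}$. In the K\"ahler case these are $g(J\cdot,J\cdot)=g$ and $d\omega=0$. All the equations are affine with constant coefficients, except for $\Ric-\lambda g=0$. Each term of the latter contains at most two derivatives in total, and its coefficient is a rational function of $g$.

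Let $\mathcal J^k$ be the set of real $k$-jets at the origin that satisfy the sign condition and $E(g)=O(k+1-e)$ for every equation. Let $E'$ denote the linearization of $E$. Let $\g_j$ be the space of symmetric tensors whose entries are homogeneous polynomials of degree $j$ and which are annihilated by the principal parts of all the $E'$, frozen at the origin. This space depends only on $g(0)$. Its dimension $c_j$ does not depend on $g(0)$, since the linear changes of coordinates that preserve the class act transitively on $\mathcal J^0$.

The first assertion below is classical; see \cite{Ga} for the Einstein equation.

\begin{lem}\label{jets}
Every element of $\mathcal J^k$ is the $k$-jet of a real analytic member of the class. The set $\mathcal J^k$ is a connected real analytic manifold of dimension $c_0+\dots+c_k$.
\end{lem}

\begin{proof}
Represent the jet by a polynomial $g$ of degree at most $k$. In cases (a) and (d), $g$ itself belongs to the class near the origin.

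In case (b), write $g_{i\bar j}=\varphi_{i\bar j}$ with $\varphi$ a polynomial. Since $\Ric-\lambda g=O(k-1)$, we have
$$\log\det(\varphi_{i\bar j})+\lambda\varphi=p+O(k+1)$$
for a pluriharmonic polynomial $p$. By the Cauchy--Kovalevskaya theorem, the equation without the error term has a solution with the same Cauchy data as $\varphi$ on $x_1=0$. This solution is $\varphi+O(k+3)$.

In case (c), write $g=\epsilon\,dt^2+q_t$ with $t=x_m$. For analytic metrics, the Bianchi identity reduces $\Ric=\lambda g$ to the evolution equations, which are solved for $\partial_t^2q_t$, and the constraints on $t=0$. Set $\kappa=\frac12\partial_tq_t|_{t=0}$ and $\pi=\kappa-(\tr\kappa)q_0$. The constraints say that $\operatorname{div}\pi=0$, and that the scalar curvature of $q_0$ is a quadratic expression in $\pi$ plus a constant. Our data satisfy them up to $O(k-1)$. Replace $q_0$ by $e^{2\psi}q_0$ and $\pi$ by $\pi+dx_{m-1}\odot\mu$, where $\mu$ is a one-form. The constraints can then be solved for $\partial_{m-1}^2\psi$ and $\partial_{m-1}\mu$. The solution with zero Cauchy data on $x_{m-1}=0$ has $\psi=O(k+1)$ and $\mu=O(k)$. Solving the evolution equations with the new data gives an Einstein metric of the form $g+O(k+1)$.

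It follows that $\mathcal J^k\to\mathcal J^{k-1}$ is onto. Its fibers are given by affine systems of constant rank with kernel $\g_k$. Hence it is an analytic affine bundle. Since $\mathcal J^0$ is convex of dimension $c_0$, the lemma follows.
\end{proof}

Now let $K\supset\C$ be an algebraically closed field, and let $g$ be a nondegenerate symmetric matrix over $K$ satisfying the equations of order zero. For a covector $\xi\in K^m$, let $\g(\xi)$ be the common kernel of the principal symbols of the $E'$ at $\xi$. If $\xi$ is null, the symbol of the linearized Ricci tensor is
\begin{equation}\label{ricci}
h\mapsto\xi\odot\tilde h\xi,\qquad\text{where }\ \tilde h=h-\tfrac12(\tr h)g.
\end{equation}
We call a null covector $\xi$ \emph{admissible} if $\xi_m\ne0$ and, in cases (a) and (b), both its $(1,0)$ part $\xi'$ and its $(0,1)$ part $\xi''$ are nonzero. The null cone is irreducible, and the admissible covectors form a dense Zariski open subset of it.

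\begin{lem}\label{symbol}
If $\xi$ is admissible, then $\g(\xi)\neq0$, and $\xi\odot X\in\g(\xi)$ only for $X=0$.
\end{lem}

\begin{proof}
In cases (a) and (b), $\xi'\odot\xi''\in\g(\xi)$, because $2\ip{\xi'}{\xi''}=\ip\xi\xi=0$. If $\xi\odot X$ is of type $(1,1)$, then $\xi'\odot X'=\xi''\odot X''=0$, and so $X=0$.

In case (c), the covectors $\mu$ with $\mu_m=0=\ip\mu\xi$ form a space of dimension at least two. It contains a null $\mu\ne0$, and $\mu\odot\mu\in\g(\xi)$. The equations $\xi_mX_i+\xi_iX_m=0$ give first $X_m=0$ and then $X=0$.

In case (d), $\g(\xi)=Kg$, while $\xi\odot X$ has rank at most two.
\end{proof}

\subsection{The generic immersion}

Fix a class and a nondegenerate inner product on $\R^N$, where $N=s-1$. Let $\mathfrak q$ be the ideal of real differential polynomials in the $g_{ij}$ that vanish on the whole class. It is prime by Lemma \ref{jets}. \emph{From now on we assume that there is no polynomial $\Phi$ as in the introduction}, and we seek a contradiction.

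\begin{pro}\label{field}
There are a real closed field $F\supset\R$, commuting $\R$-linear derivations $\partial_1,\dots,\partial_m$ of $F$, and $f\in F^N$ with the following property. For $g_{ij}=\ip{\partial_if}{\partial_jf}$, a differential polynomial $\Phi$ satisfies $\Phi(g)=0$ if and only if $\Phi\in\mathfrak q$.
\end{pro}

\begin{proof}
Let $\mathcal A$ be the ring of real differential polynomials in $f_1,\dots,f_N$. Let $I\subset\mathcal A$ consist of those that vanish identically on every immersion whose induced metric belongs to the class. The ideal $I$ is radical and stable under the $\partial_i$. Moreover, $\sum a_j^2\in I$ implies that all $a_j\in I$.

The set $\{\Phi(g):\Phi\notin\mathfrak q\}$ is multiplicative, and it misses $I$ by our assumption. Hence it misses some prime $\mathfrak p$ that is minimal over $I$. By minimality, for each $a\in\mathfrak p$ there is $b\notin\mathfrak p$ with $ab\in I$. Then
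$$b^2\partial_ia=b\,\partial_i(ab)-ab\,\partial_ib\in I,$$
so $\partial_ia\in\mathfrak p$. If $a=\sum a_j^2$, then $\sum(ba_j)^2\in I$, so all $a_j\in\mathfrak p$. Thus the fraction field of $\mathcal A/\mathfrak p$ is a formally real differential field. Let $F$ be a real closure of it, to which the derivations extend uniquely.
\end{proof}

Set $K=F(\sqrt{-1})$, which is algebraically closed. Note that $\det g\ne0$. The \emph{tangent space} is the span of the $\partial_if$ in $K^N$, and the \emph{normal space} is its orthogonal complement. The \emph{osculating space} $\mathcal O$ is the span of the $\partial_if$ and the $\partial_i\partial_jf$.

For $a\in K$, define the Taylor series
$$\hat a=\sum_\gamma(\partial^\gamma a)\,y^\gamma/\gamma!\in K[[y_1,\dots,y_m]].$$
The map $a\mapsto\hat a$ is a ring homomorphism that takes $\partial_i$ to $\partial/\partial y_i$. On power series, $\partial_i$ will always mean $\partial/\partial y_i$. In particular, $E(\hat g)=0$ for all the equations of the class.

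By a \emph{variation} we mean any $\R$-linear derivation $\delta$ of $K$. It acts on power series coefficient by coefficient, and this action commutes with $\partial/\partial y_i$. Therefore $E'(\delta\hat g)=0$, where $E'$ is taken at $\hat g$. Also,
\begin{equation}\label{first}
\delta\hat g=D(\delta\hat f),\qquad\text{where }\ (Du)_{ij}=\ip{\partial_i\hat f}{\partial_ju}+\ip{\partial_j\hat f}{\partial_iu}.
\end{equation}

\begin{lem}\label{lift}
Let $h$ be a symmetric tensor with entries in $K[[y]]$ such that $E'(h)=O(k+1-e)$ for every equation. Then $h=\delta\hat g+O(k+1)$ for some variation $\delta$.
\end{lem}

\begin{proof}
Consider the $K$-vector space of $k$-jets of such tensors. The lowest homogeneous part of a nonzero element lies in some $\g_j$, now taken over $K$. This space still has dimension $c_j$, since a minor of its defining matrix vanishes in $K$ exactly when it vanishes on $\mathcal J^0$. So the space of $k$-jets has dimension at most $c_0+\dots+c_k$.

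On the other hand, Lemma \ref{jets} and Proposition \ref{field} show that at least $c_0+\dots+c_k$ of the elements $\partial^\gamma g_{ij}$, $|\gamma|\leq k$, are algebraically independent over $\R$. A derivation of $K$ can take arbitrary values on them. Hence the $k$-jets of the $\delta\hat g$ fill the space.
\end{proof}

\subsection{Amplitudes}

Let $\Omega$ be the space of K\"ahler differentials of $K$ over $\R$, with universal derivation $\dd\colon K\to\Omega$. Variations are the same as $K$-linear forms on $\Omega$. The rule $\partial_i(a\,\dd b)=\partial_ia\,\dd b+a\,\dd\partial_ib$ makes $\Omega$ a module over the ring $\mathcal D=K[\partial_1,\dots,\partial_m]$ of differential operators. The graded ring of $\mathcal D$ is the polynomial ring $K[\xi]$.

A finite set of generators filters a $\mathcal D$-module by the order of their derivatives. We use the following standard fact \cite[Appendix D]{HTT}: \emph{the support in $K^m$ of the associated graded module does not depend on the generators, and the support for a submodule is contained in the support for the module.}

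Let $B$ be a subspace with $\mathcal O\subset B\subset K^N$. Let $\Omega_B$ be the $\mathcal D$-module generated by the elements $\ip{\dd f}{b}$, $b\in B$. Then $\gr\Omega_B$ is the quotient of $K[\xi]\otimes B$ by a graded module of relations. An \emph{amplitude at $\xi$} is a linear form $\eta\in B^*$ that annihilates the values at $\xi$ of all these relations. The space $L_B(\xi)$ of amplitudes is nonzero exactly when $\xi$ is in the support.

Given $\eta\in L_B(\xi)$ and $l\geq0$, send $\partial^\gamma\ip{\dd f}b$ to $\xi^\gamma\eta(b)$ if $|\gamma|=l$, and to $0$ if $|\gamma|<l$. This defines a linear form on the span of these elements. Extending it to $\Omega$, we obtain a variation $\delta$ such that
\begin{equation}\label{wave}
\ip{\delta\hat f}{\hat b}=\eta(b)\,\xi(y)^l/l!+O(l+1)\quad\text{for all }b\in B,
\end{equation}
where $\xi(y)=\sum\xi_iy_i$. We write $A_\eta$ for the symmetric tensor with entries $\eta(\partial_i\partial_jf)$.

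\begin{lem}\label{amp}
If $\xi$ is admissible, then $L_B(\xi)\neq0$. Moreover, for every $\eta\in L_B(\xi)$ the following hold.
\begin{enumerate}[(i)]
\item $\eta$ vanishes on the tangent space, and $\delta\hat g=O(l)$ whenever $\delta$ satisfies \eqref{wave} with $l\geq3$.
\item In case (c), $\tilde A_\eta\xi=0$.
\end{enumerate}
\end{lem}

\begin{proof}
We have
\begin{equation}\label{dg}
\dd g_{ij}=\partial_i\ip{\dd f}{\partial_jf}+\partial_j\ip{\dd f}{\partial_if}-2\ip{\dd f}{\partial_i\partial_jf}.
\end{equation}
So the module $\Omega_g$ generated by the $\dd g_{ij}$ is contained in $\Omega_B$. Take $0\ne h\in\g(\xi)$. For every $l$, Lemma \ref{lift} gives a variation with $\delta\hat g=h\,\xi(y)^l/l!+O(l+1)$. Evaluating this variation on a relation of degree $l$ of $\gr\Omega_g$, we see that $h$ annihilates the value of the relation at $\xi$. Thus $\xi$ is in the support for $\Omega_g$, and hence in the support for $\Omega_B$.

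Now let $\delta$ satisfy \eqref{wave} with $l\geq3$, and set $X_i=\eta(\partial_if)$. By \eqref{dg},
$$\delta\hat g=2(\xi\odot X)\,\xi(y)^{l-1}/(l-1)!+O(l).$$
Since $E'(\delta\hat g)=0$, we get $\xi\odot X\in\g(\xi)$. So $X=0$ by Lemma \ref{symbol}, which proves (i).

By \eqref{dg} again, the part of degree $l$ of $\delta\hat g_{ij}$ is
$$\partial_iY_j+\partial_jY_i-2(A_\eta)_{ij}\,\xi(y)^l/l!$$
for some polynomials $Y_i$. In case (c), the frozen principal part of the linearized Ricci operator annihilates this tensor. It also annihilates $\partial_iY_j+\partial_jY_i$. Now (ii) follows from \eqref{ricci}.
\end{proof}

For $B=K^N$ we write $L(\xi)$, and we identify $B^*$ with $K^N$ by the inner product. Then $L(\xi)$ consists of normal vectors, and $A_\eta$ is the second fundamental form in the direction $\eta$. The space $L(\xi)$ is the kernel of a matrix that is polynomial in $\xi$. Let $U$ be the set of admissible covectors at which $\dim L(\xi)$ is least. It is Zariski open and dense in the null cone. The spaces $L(\xi)$ form a vector bundle of positive rank over $U$, whose total space $\mathcal L$ is irreducible.

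\section{Euclidean case}\label{SecEuc}

In this section we prove Theorem A. The inequality $N<s$ enters through the next lemma.

\begin{lem}\label{compat}
There is a nonzero operator $P(h)=\sum P^{ij}h_{ij}$, with $P^{ij}=P^{ji}\in\mathcal D$, such that $P\circ D=0$. If $\sigma(\tau)$ denotes its principal symbol, viewed as a symmetric bilinear form on covectors, then $\sigma(\xi+\zeta)(\xi,\zeta)$ does not vanish identically on pairs of null covectors.
\end{lem}

\begin{proof}
View $D$ as a matrix over $\mathcal D$. On operators $P$ of order at most $r$, the map $P\mapsto P\circ D$ is $K$-linear from a space of dimension $s\binom{r+m}{m}$ to one of dimension $N\binom{r+1+m}{m}$. Since $N<s$, it has a nonzero kernel for large $r$.

The top order part of $P\circ D=0$ reads $\sum\sigma^{ij}(\tau)\tau_j\,\partial_if=0$. Thus $\sigma(\tau)(\tau,\cdot)=0$. Choose $a$ with $\ip aa\ne0$ and $\sigma(a)\ne0$. Then $\sigma(a)$ is nonzero on $a^\perp$, so there is $b\in a^\perp$ with $\ip bb\neq0$ and $\sigma(a)(b,b)\ne0$. Rescale $b$ so that $\ip bb=-\ip aa$. The covectors $\xi=a+b$ and $\zeta=a-b$ are null, and
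$$\sigma(\xi+\zeta)(\xi,\zeta)=-\sigma(2a)(b,b)\ne0.\qedhere$$
\end{proof}

We let $P$ act on power series through the Taylor series of its coefficients. The following result holds for any signature of the ambient space.

\begin{pro}\label{null}
The span $\N$ of the spaces $L(\xi)$, $\xi\in U$, is a nonzero null subspace of the normal space, and it is invariant under conjugation.
\end{pro}

\begin{proof}
By Lemma \ref{amp}, $\N$ is nonzero and normal. The conjugation of $K$ fixes $f$ and commutes with the $\partial_i$. Hence it maps $L(\xi)$ onto $L(\bar\xi)$, and so it preserves $U$ and $\N$.

Let $\xi,\zeta\in U$ be linearly independent, and take $\eta\in L(\xi)$ and $\eta'\in L(\zeta)$. Let $r$ be the order of $P$, and fix $l\geq r+3$. By \eqref{wave}, there are variations $\delta,\delta'$ with
$$u:=\delta\hat f=\eta\,\xi(y)^l/l!+O(l+1),\qquad u':=\delta'\hat f=\eta'\,\zeta(y)^l/l!+O(l+1).$$
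Applying $\delta'$ to \eqref{first} gives
\begin{equation}\label{second}
\delta'\delta\hat g=D(\delta'u)+\beta,\qquad\text{where }\ \beta_{ij}=\ip{\partial_iu}{\partial_ju'}+\ip{\partial_ju}{\partial_iu'}.
\end{equation}

Applying $\delta'\delta$ to an equation of the class gives
$$E'(\delta'\delta\hat g)=-E''(\delta\hat g,\delta'\hat g).$$
The right-hand side vanishes if $E$ is affine. For the Einstein equation it is $O(2l-2)$, because $\delta\hat g$ and $\delta'\hat g$ are $O(l)$ by Lemma \ref{amp}, and each term carries at most two derivatives. Hence Lemma \ref{lift}, with $k=2l-1$, provides a variation $\delta''$ such that
$$\delta'\delta\hat g=\delta''\hat g+O(2l)=D(\delta''\hat f)+O(2l).$$
Together with \eqref{second} and $P\circ D=0$, this shows that $P(\beta)=O(2l-r)$.

On the other hand,
$$\beta=\frac{2\ip\eta{\eta'}}{(l-1)!^2}\,(\xi\odot\zeta)\,\xi(y)^{l-1}\zeta(y)^{l-1}+O(2l-1).$$
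Consider the binary form $p(t_1,t_2)=\sigma(t_1\xi+t_2\zeta)(\xi,\zeta)$ of degree $r$. In the independent variables $z_1=\xi(y)$ and $z_2=\zeta(y)$, the vanishing of the part of degree $2l-2-r$ of $P(\beta)$ reads
$$\ip\eta{\eta'}\;p(\partial_{z_1},\partial_{z_2})\big(z_1^{l-1}z_2^{l-1}\big)=0.$$
Since $l-1\geq r$, the monomials of $p$ produce distinct nonzero monomials. Thus $\ip\eta{\eta'}p=0$, and in particular
$$\ip\eta{\eta'}\;\sigma(\xi+\zeta)(\xi,\zeta)=0.$$
This holds on a dense subset of the irreducible variety $\mathcal L\times\mathcal L$. The second factor is not identically zero there, by Lemma \ref{compat}. Therefore the first factor is, and $\N$ is null.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take the Euclidean inner product on $\R^N$ and suppose that no polynomial $\Phi$ exists. By Proposition \ref{null}, there is $0\ne\eta\in K^N$ with $\ip\eta{\bar\eta}=0$. But $\ip\eta{\bar\eta}$ is the sum of the squares of the real and imaginary parts of the entries of $\eta$, and $F$ is an ordered field. This is a contradiction. The last assertion now follows from the Janet--Cartan theorem.
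\end{proof}

\begin{remark}
Let $(M^{2n},\omega)$ be a compact K\"ahler manifold with $n\ge2$. For a residual set of smooth K\"ahler metrics in $[\omega]$, no nonempty open subset of $M^{2n}$ immerses isometrically in $\R^{s-1}$. Indeed, in a holomorphic chart, the potentials realize all K\"ahler jets at any given point. So $\Phi\neq0$ at that point is an open and dense condition, and we can impose it on a countable dense set of points.
\end{remark}

\section{Pseudo-Euclidean case}\label{SecInd}

When the ambient metric is indefinite, Proposition \ref{null} is no longer a contradiction by itself, and we have to compare $\N$ with the Gauss equation. Throughout this section we consider class (c) with $m=4$ and $N=9$. Thus the normal space has dimension five.

Let $R$ be the curvature tensor of $g$, and let $W^\pm$ be the two halves of its Weyl tensor. Fix a volume form over $K$. Let $R*$ be the endomorphism of $\Lambda^2$ that represents the bilinear form $R$ with respect to the wedge product. In terms of $W^\pm$,
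$$\tr(R*)^3=\pm\big(\tr(W^++c)^3-\tr(W^-+c)^3\big),$$
where $c$ is a constant multiple of $\lambda$. We claim that
\begin{equation}\label{generic}
\tr(R*)^3\neq0,\quad\text{and each of $W^+$, $W^-$ has three distinct eigenvalues.}
\end{equation}
In fact, the square of this trace and the product of the two discriminants are real rational functions of the $2$-jet of $g$. Neither vanishes identically on $\mathcal J^2$, where every Weyl tensor occurs. So \eqref{generic} follows from Proposition \ref{field}.

For a symmetric tensor $A$, let
$$(A\wedge A)(X,Y,Z,V)=A(X,V)A(Y,Z)-A(X,Z)A(Y,V).$$
We say that a space $\Q$ of symmetric tensors \emph{generates} $R$ if $R$ is a sum of tensors $A\wedge A$ with $A\in\Q$. We say that $\Q$ is \emph{covering} if, for a Zariski dense set of null covectors $\xi$, there is $0\ne A\in\Q$ with $\tilde A\xi=0$.

\begin{lemmaA}
Assume \eqref{generic}, and let $\dim\Q\leq3$.
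\begin{enumerate}[(i)]
\item If $\Q$ generates $R$, then $\dim\Q=3$.
\item If $\Q$ is covering, then $\dim\Q=3$ and $\Q$ does not generate $R$.
\end{enumerate}
\end{lemmaA}

\begin{proof}
(i) A generic pencil of symmetric tensors is diagonal in some basis $e_1,\dots,e_4$. A tensor $R$ generated by it is diagonal in the basis $e_i\wedge e_j$. Then $R*$ interchanges the lines spanned by complementary elements of this basis, so $\tr(R*)^3=0$. This is a polynomial identity, and so it holds for every pencil. Now (i) follows from \eqref{generic}.

(ii) The map $A\mapsto\tilde A$ is an involution in dimension four. Let $\tilde\Q$ be the image of $\Q$, and let $\mathcal Z\subset\mathbb P^3$ be the quadric surface of null directions. The variety
$$\{([C],[\xi])\in\mathbb P(\tilde\Q)\times\mathcal Z:\ C\xi=0\}$$
has an irreducible component $Y$ that maps onto $\mathcal Z$. Let $Y'$ be the image of $Y$ in $\mathbb P(\tilde\Q)$.

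The set $Y'$ is not a point, because the null covectors span $K^4$. Suppose that $Y'=\mathbb P^2$. At a general point of $Y$, differentiate $C\xi=0$ and pair the result with $\xi$. We find that $\dot C(\xi,\xi)=0$ for all $\dot C\in\tilde\Q$. Then every member of $\tilde\Q$ vanishes on $\mathcal Z$ and is a multiple of $g$, which is absurd.

Hence $Y'$ is a curve, and the kernel of a general $C\in Y'$ meets $\mathcal Z$ in a curve. So either $C$ has rank one, or its kernel is a null plane.

Suppose first that the general $C$ is a square $\ell\odot\ell$. If $\ell_1,\ell_2,\ell_3$ are independent, the only squares in the span of their squares are the multiples of those three. Since $\dim\tilde\Q\leq3$, the covectors $\ell$ must lie in a plane $\Pi$. Thus $\tilde\Q=\Sym^2\Pi$ has dimension three. If $\Pi$ is nondegenerate, a reflection fixing $\Pi$ pointwise fixes $\Q$ pointwise and changes the sign of the volume form. Then every $R$ generated by $\Q$ has $\tr(R*)^3=0$. This polynomial identity persists for degenerate $\Pi$, so $\Q$ does not generate our $R$.

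Suppose now that the general kernel is a null plane. Write $K^4=S_+\otimes S_-$, where $S_\pm$ are the spinor planes. After possibly exchanging the factors, the kernel is $v\otimes S_-$, where $[v]$ ranges over a dense subset of $\mathbb P(S_+)$. By symmetry of $C$, we have $C=v^2\otimes\phi$ with $0\ne\phi\in\Sym^2S_-$.

Take four such elements $v_j^2\otimes\phi_j$, with distinct $[v_j]$. The first three are independent, so they span $\tilde\Q$. Also, $v_4^2$ is a combination of $v_1^2,v_2^2,v_3^2$ with nonzero coefficients. It follows that all the $\phi_j$ are proportional. Therefore $\tilde\Q=\Sym^2S_+\otimes\phi$ for a fixed $\phi$, and this space equals $\Q$ because its elements are trace-free.

For $A=\psi\otimes\phi$, equivariance shows that the $W^-$ part of $A\wedge A$ is a multiple of $\phi^2\in\Sym^4S_-$. As an endomorphism of $\Sym^2S_-$, this is the trace-free part of an operator of rank one, so it has a repeated eigenvalue. By \eqref{generic}, $\Q$ does not generate $R$.
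\end{proof}

We can now complete the argument.

\begin{proof}[Proof of Theorem B]
There are finitely many signatures, and $\mathfrak q$ is prime. Hence it suffices to find $\Phi$ for each signature and then multiply. Suppose that there is none for some signature, and let $f$ and $\N$ be as above.

Let $Z=\mathcal O^\perp$, which is the space of normal vectors $\nu$ with $A_\nu=0$. Let $N_1$ be the first normal space, that is, the span of the vectors
$$\alpha_{ij}=\partial_i\partial_jf-\textstyle\sum_k\Gamma_{ij}^k\partial_kf.$$
It is the orthogonal complement of $Z$ in the normal space, and its radical is $Z_0=Z\cap Z^\perp$.

\begin{fact}\label{f1}
$\N\subset Z$.
\end{fact}

Since $\N$ is null and the normal space has dimension five, $\dim\N\leq2$. If $A_\eta\neq0$ at some point of $\mathcal L$, then this holds on a dense open subset of $\mathcal L$. By Lemma \ref{amp}, the space $\{A_\eta:\eta\in\N\}$ would then be covering and of dimension at most two. This contradicts the Algebraic Lemma.

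\begin{fact}\label{f2}
$\N\subset Z_0$.
\end{fact}

The symmetric matrices $\tau$ with $\sum\tau^{ij}\alpha_{ij}=0$ form a space $\mathcal T$ of dimension at least five. For $\tau\in\mathcal T$, the operator
$$\Lambda_\tau=\textstyle\sum_{i,j}\tau^{ij}\big(\partial_i\partial_j-\sum_k\Gamma_{ij}^k\partial_k\big)$$
annihilates $f$. Apply $\dd$ to $\Lambda_\tau f=0$. The differentials of the coefficients appear multiplied by vectors of $\mathcal O$, and so
\begin{equation}\label{rel}
\ip{\Lambda_\tau\dd f}{\nu}=0\quad\text{for all }\nu\in Z.
\end{equation}
The top order part of this relation gives $\tau(\xi,\xi)\ip\eta\nu=0$ for $\eta\in L(\xi)$. Choose $\tau$ not proportional to $g^{-1}$, so that $\tau(\xi,\xi)$ is not identically zero on the null cone. Since $\mathcal L$ is irreducible, $\N\perp Z$. Together with Fact \ref{f1}, this proves Fact \ref{f2}.

\medskip
Set $\Q=\{A_\eta:\eta\in N_1\}$, which is isomorphic to $N_1/Z_0$. The Gauss equation, written in an orthonormal basis of a complement of $Z_0$ in $N_1$, shows that $\Q$ generates $R$. Hence $\dim\Q\geq3$ by the Algebraic Lemma. On the other hand,
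$$5=\dim N_1+\dim Z=\dim\Q+\dim Z_0+\dim Z,$$
and $Z_0\ne0$ by Fact \ref{f2}. We conclude that $\dim\Q=3$, that $Z=Z_0$ is spanned by a null vector $\nu$, and that $\mathcal O=\nu^\perp$.

\begin{fact}\label{f3}
$\Q$ is covering.
\end{fact}

We use amplitudes for $B=\mathcal O$. Since $\ip\nu\nu=0$, the vectors $\nu$ and $\partial_j\nu$ belong to $\mathcal O$. For $\tau\in\mathcal T$, the Leibniz rule and \eqref{rel} give
\begin{equation}\label{rel2}
\Lambda_\tau\ip{\dd f}\nu=2\textstyle\sum\tau^{ij}\partial_i\ip{\dd f}{\partial_j\nu}+\ip{\dd f}{w_\tau},
\end{equation}
where $w_\tau=\Lambda_\tau\nu-2\sum\tau^{ij}\partial_i\partial_j\nu$. The requirement $w_\tau\in\mathcal O$ is a single linear condition on $\tau$. So we can satisfy it with some $\tau\in\mathcal T$ that is not proportional to $g^{-1}$. The right-hand side of \eqref{rel2} then has order at most one in $\Omega_{\mathcal O}$. Therefore $\tau(\xi,\xi)\,\eta(\nu)=0$ for all $\eta\in L_{\mathcal O}(\xi)$.

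Let $\xi$ be admissible with $\tau(\xi,\xi)\neq0$. By Lemma \ref{amp}, there is $0\neq\eta\in L_{\mathcal O}(\xi)$. This form vanishes on the tangent space and on $\nu$. Hence it is the inner product with a nonzero element of the nondegenerate space $N_1/Z_0$. Thus $0\ne A_\eta\in\Q$, and $\tilde A_\eta\xi=0$ by Lemma \ref{amp}. This proves Fact \ref{f3}.

\medskip
So $\Q$ has dimension three, is covering, and generates $R$. This contradicts the Algebraic Lemma, and hence $\Phi$ exists.

For the last assertion, take $\lambda=0$ and $\epsilon=-1$, and restrict a real analytic metric to an open set where $\Phi\ne0$. No open subset of it immerses in a flat space of dimension nine, and by \cite{Fr} it embeds locally in dimension ten.
\end{proof}

\begin{remark}
The proof does not exhibit $\Phi$. Thus it does not determine the embedding class of a particular metric, such as the Kerr metric or a Ricci-flat metric on a K3 surface. We also do not know whether Theorem B holds, with $s-1$ in place of nine, for Einstein metrics of dimension $m\geq5$.
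\end{remark}

\end{document}
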